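\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,linkcolor=black,citecolor=black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\bf Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Kl}{\operatorname{Kl}}
\newcommand{\tg}{\widetilde{g}}
\newcommand{\tG}{\widetilde{G}}
\newcommand{\bmu}{\boldsymbol{\mu}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1 & #2 \\ #3 & #4\end{smallmatrix}\right)}

\begin{document}

\title[Higher order Gauss sums over primes]{Higher order Gauss sums over primes and metaplectic Poincar\'e series}
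\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that smoothed sums of normalised Gauss sums of order $n$ over primes of norm about $X$ are
$O(X^{5/6-\delta_n})$ with an explicit $\delta_n>0$. This holds for every $n\geq 4$ other than $6$, over every
number field containing the $n$th roots of unity. Among orders $n\geq 3$, a bias as large as Kummer's is
therefore confined to $n=3$ and $n=6$. The main new input is a Type-I estimate that saves a power of the level,
proved by amplifying metaplectic Poincar\'e series along $n$th powers.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and statement of results}
The absolute value of a Gauss sum to a prime modulus is elementary, but its argument is subtle as soon as the
character has order at least $3$. Kummer noticed in 1846 that cubic Gauss sums to small prime moduli lean towards
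the positive real axis. Heath-Brown and Patterson \cite{HBP} proved that their arguments are nevertheless
equidistributed. Patterson \cite{Pat78} attributed Kummer's data to a bias of order $X^{5/6}$ in the sum of
normalised cubic Gauss sums over primes of norm up to $X$. Heath-Brown \cite{HB00} proved the upper bound
$X^{5/6+\eps}$, Dunn and Radziwi\l\l\ \cite{DR} proved a smoothed asymptotic under the Generalised Riemann
Hypothesis, and an unconditional asymptotic is given in the preprint \cite{OAIa}.

Much less is known in higher orders. Patterson \cite{Pat87} obtained equidistribution with a power saving for
each $n$, the exponent being $19/20$ when $n=4$. David, Dunn, Hamieh and Lin \cite{DDHL} reduced this to
$5/6+\eps$ for smoothed quartic sums over $\Q(i)$, and conjectured that the true exponent is $3/4$. They also
raised the problem of reaching $5/6+\eps$ when $n\geq5$ \cite[\S1.2]{DDHL}. The obstacle is that the conductor
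of the Dirichlet series in the Type-I sums grows with $n$. Ma \cite{Ma} has strong bounds over $\mathbb{F}_q(t)$
for large $q$, and conjectures the exponent $1/2+1/n$ over number fields when $n$ is a prime power.

In this paper we go below $5/6$ in every order $n\geq 4$ except $n=6$, where this is impossible.

We first set up notation. Fix $n\geq3$ and a number field $K$ containing the $n$th roots of unity. Put
\[
m:=n/\gcd(n,2),
\]
so that $K$ contains the group $\bmu_{2m}$ of $2m$th roots of unity. Let $S$ be a finite set of places containing
the archimedean places, the places dividing $2m$ and the places ramified over $\Q$. We take $S$ large enough that
the ring $R$ of $S$-integers is a principal ideal domain. Put
\[
F:=\prod_{v\in S}K_v,\qquad N(x):=\prod_{v\in S}|x|_v \quad (x\in F),
\]
so that $N(c)=|R/cR|$ for $0\neq c\in R$. Let $\psi$ be the restriction to $F$ of the standard character of
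$\mathbb{A}_K/K$, whose archimedean part is $e^{2\pi i\operatorname{Tr}(x)}$.

Fix a character $\eta$ of $\bmu_{2m}$ of order $n$. In terms of the $2m$th power residue symbol, put
$\chi_c(d):=\eta\big(\big(\frac dc\big)\big)$ if $(d,c)=1$, and $\chi_c(d):=0$ otherwise. For $\nu\in R$ and
$0\neq c\in R$, the Gauss sums of order $n$ are
\[
g(\nu,c):=\sum_{d \bmod c}\chi_c(d)\psi\Big(\frac{\nu d}{c}\Big),\qquad g(c):=g(1,c),\qquad
\tg(c):=\frac{g(c)}{N(c)^{1/2}}.
\]
Let $\Lambda$ and $\mu$ be the von Mangoldt and M\"obius functions on $R$. For $X>0$ let $[X]\in F^\times$ have
component $X^{1/[K:\Q]}$ at each archimedean place and $1$ at each finite place, so that $N([X])=X$. A function
on $F$ or $F^\times$ is called smooth if it is smooth in the archimedean variables and locally constant in the
others.

\begin{theorem}\label{mainthm}
Let $n\geq4$ with $n\neq 6$, and put
\[
\theta_4:=\frac{13}{16},\qquad \theta_n:=\frac56-\frac{m-3}{6(3m^2-m-3)}\quad (n\geq 5).
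\]
Let $W:F^\times\to\C$ be smooth with compact support. Then for $X\geq1$ and $\eps>0$ we have
\[
\sum_{0\neq c\in R}\tg(c)\Lambda(c)W\Big(\frac{c}{[X]}\Big)\ll_{\eps,W}X^{\theta_n+\eps}.
\]
\end{theorem}

In every case $\theta_n<5/6$. For example $\theta_5=\theta_{10}=111/134$, $\theta_7=227/274$ and
$\theta_8=34/41$. Since $S$ may be enlarged, the weight $W$ can encode any fixed congruence condition and any
fixed Gr\"ossencharakter. For $K=\Q(i)$ and $S=\{\infty,1+i\}$ it covers the sum in \cite[Theorem~1.1]{DDHL} for
each fixed angular frequency.

\begin{remark}
Neither $n=3$ nor $n=6$ can be included. For $K=\Q(\zeta_3)$ and suitable $W$, the cubic sum has order
$X^{5/6}$ by \cite{OAIa} (or, conditionally, by \cite{DR}). Lemma \ref{mobiuslem} below turns the sextic sum
into a cubic one with a different weight, so the same is true for $n=6$.
\end{remark}

The main ingredient is the following estimate for Gauss sums over the multiples of a given element.

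\begin{theorem}\label{levelthm}
Let $n\geq3$, and let $W:F^\times\to\C$ be smooth with compact support. Then for squarefree $b\in R$,
$X\geq1$ and $\eps>0$ we have
\[
\sum_{0\neq c\in bR}\tg(c)W\Big(\frac{c}{[X]}\Big)\ll_{\eps,W}
X^{\frac12+\eps}N(b)^{-\frac1{n+2}}+X^{\frac12+\frac1n+\eps}N(b)^{-\frac12-\frac{2}{n+2}}.
\]
\end{theorem}

The second term accounts for the pole of Kubota's Dirichlet series. In place of the first term, the convexity
bound for that series gives $X^{1/2+\eps}N(b)^{(n-4)/4}$. The exponent of $N(b)$ in Theorem \ref{levelthm} is
negative for all $n$.

Theorem \ref{mainthm} also bounds the higher moments that occur in Weyl's criterion.

\begin{corollary}\label{momentcor}
Let $k\geq1$ be an integer with $n\nmid 6k$. For $W$, $X$ and $\eps$ as in Theorem \ref{mainthm} we have
\[
\sum_{0\neq c\in R}\tg(c)^k\Lambda(c)W\Big(\frac{c}{[X]}\Big)\ll_{\eps,k,W}X^{\theta_{n/\gcd(n,k)}+\eps}.
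\]
\end{corollary}

These are upper bounds for smoothed sums, and they fall well short of the asymptotics conjectured in
\cite{DDHL,Ma}. We have aimed for one argument that covers all orders and all fields, and have not tried to
optimise the exponent for any particular small $n$.

\subsection{Overall strategy of the paper}\label{overall}
This sketch ignores units, the places in $S$ and factors $X^\eps$. Nothing later depends on it.

We start from $\Lambda=\mu*\log$, which leads to the sums
\begin{equation}\label{sketchsum}
\sum_{N(a)\sim A}\ \sum_{N(b)\sim B}\mu(a)\,\tg(ab),\qquad AB\asymp X.
\end{equation}
If $A$ is small, this is a Type-I sum. It is also a Type-I sum if $B$ is small. The reason is that
$\mu(c)\tg(c)$ is, up to a Gr\"ossencharakter, the Gauss sum attached to the product of $\chi_c$ with the
quadratic symbol. So we do not need Vaughan's identity, and we never meet a sum over three variables of size
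$X^{1/3}$. The quartic case of this relation is recorded in \cite[Remark~1.3]{DDHL}, and a homological
counterpart appears in \cite{Ma}. Relations of this kind are used to estimate M\"obius sums in \cite{OAIb,Ji}.
Our reduction is carried out in \S\ref{redsec}.

Suppose then that $B\leq A$. Twisted multiplicativity makes \eqref{sketchsum} a bilinear form in a residue
symbol of order $m$. The large sieve inequalities of Goldmakher and Louvel \cite{GL} for $m=2$, and of de Faveri
\cite{dF} for $m\geq4$, bound it by $X^{5/6}$ when $B=X^{1/3}$ and by a smaller power for larger $B$. The earlier
inequality of Blomer, Goldmakher and Louvel \cite{BGL} would give $X^{5/6}$ throughout this range. See
\S\ref{sievesec} and \S\ref{type2sec}.

It remains to reach a level slightly beyond $X^{1/3}$ in the Type-I sums. For this we need
\begin{equation}\label{sketchgoal}
\sum_{\substack{N(c)\sim X\\ b\mid c}}\tg(c)\ll X^{1/2}N(b)^{-\delta}\quad\text{for some }\delta>0,
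\qquad N(b)\approx X^{1/3}.
\end{equation}
We do not use a functional equation. The left side of \eqref{sketchgoal} is the first Fourier coefficient of an
incomplete metaplectic Eisenstein series on $\Gamma_0(b)$. The $L^2$-norm of this series is easy to estimate,
because $g(0,c)$ vanishes unless $c$ is an $n$th power. This gives \eqref{sketchgoal} with $\delta=0$, and so
leads once more to the exponent $5/6$.

To gain a power of $N(b)$ we observe that $g(\pi^n,c)=g(c)$ when the prime $\pi$ does not divide $c$. The first
Fourier coefficient therefore reappears at every index $\pi^n$, up to terms of the same shape with a higher
level or a shorter length. We pair the Eisenstein series with the sum of the Poincar\'e series of indices
$\pi^n$, $N(\pi)\approx L$. By Weil's bound for Kloosterman sums these are almost orthogonal as long as
$L^{1+n/2}\leq N(b)$, and the Cauchy--Schwarz inequality then saves $L^{1/2}=N(b)^{1/(n+2)}$. The extra terms are
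removed by a bounded number of iterations. The norm estimates are in \S\ref{metasec} and the amplification is in
\S\ref{type1sec}.

Amplification is a standard device for automorphic forms on linear groups, see for instance \cite{IS}. The
repetition of one sum at all perfect powers in a family of power residue twists is a key idea of \cite{OAIb},
where it is combined with Poisson summation and the quadratic large sieve. Here we apply it to the Fourier
coefficients of a single automorphic form of large level. None of the results of \cite{OAIa,OAIb,Ji} is used in
our proofs. The only preprint on which we rely is \cite{dF}. It is not needed for Theorem \ref{levelthm}, or for
Theorem \ref{mainthm} when $n=4$.

\section{Conventions}
Implied constants may depend on $n$, $K$, $S$, $\eps$, and on the weights and compact sets named in each
statement. The value of $\eps>0$ may change from line to line. We write $a\sim A$ for $A<a\leq2A$. Divisibility
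and coprimality refer to the ring $R$.

The ring $R$ is discrete and cocompact in $F$, and the characters of $F/R$ are the maps $x\mapsto\psi(\nu x)$
with $\nu\in R$. We normalise Haar measure on $F$ so that $F/R$ has volume $1$. By the $S$-unit theorem,
$\{x\in F^\times:N(x)=1\}/R^\times$ is compact. We can therefore fix a set $\mathcal{R}$ containing one generator
of each nonzero ideal of $R$, such that
\begin{equation}\label{reps}
\{a/[N(a)]:a\in\mathcal{R}\}\quad\text{is relatively compact in }F^\times.
\end{equation}

A family of smooth functions on $F^\times$ is \emph{bounded} if its members are supported in one compact set,
are invariant under one open subgroup of $\prod_{v\in S,\,v\nmid\infty}K_v^\times$, and have uniformly bounded
archimedean derivatives of each order. The multiplicative translates of a bounded family by the elements of a
compact subset of $F^\times$ again form a bounded family.

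\section{Gauss sums of order \texorpdfstring{$n$}{n}}\label{gausssec}
Background for this section can be found in \cite{BB} and \cite[Chap.~8]{IR}. Let
$(\cdot,\cdot)_S=\prod_{v\in S}(\cdot,\cdot)_v$ be the product of the Hilbert symbols of degree $2m$, normalised
so that the reciprocity law reads
\begin{equation}\label{recip}
\Big(\frac ab\Big)=(b,a)_S\Big(\frac ba\Big)\qquad\text{for coprime nonzero }a,b\in R.
\end{equation}
The factor $(b,a)_S$ depends only on the classes of $a$ and $b$ in the finite group $F^\times/F^{\times 2m}$.

For a prime $\pi$, the character $\chi_\pi$ of $(R/\pi R)^\times$ has order exactly $n$. A change of variables
and the Chinese remainder theorem give
\begin{align}
g(r\nu,c)&=\overline{\chi_c(r)}\,g(\nu,c)&&\text{if }(r,c)=1,\label{rel1}\\
g(\nu,ab)&=\chi_a(b)\chi_b(a)\,g(\nu,a)g(\nu,b)&&\text{if }(a,b)=1.\label{rel2}
\end{align}
Evaluating at prime powers, we find that
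\begin{equation}\label{rel3}
|\tg(c)|=\mu^2(c),\qquad\text{and}\qquad g(0,c)=0\ \text{ unless $cR$ is the $n$th power of an ideal}.
\end{equation}

\begin{lemma}\label{heckelem}
Let $\pi\in R$ be prime and $0\neq c\in R$. Then
\[
g(\pi^n,c)=\begin{cases}
g(c)&\text{if }\pi\nmid c,\\
0&\text{if }\pi\mid c\text{ and }\pi^n\nmid c,\\
\big(N(\pi)^n-N(\pi)^{n-1}\big)g(c')&\text{if }c=\pi^nc'\text{ with }\pi\nmid c',\\
N(\pi)^n g(c')&\text{if }c=\pi^nc'\text{ with }\pi\mid c'.
\end{cases}
\]
\end{lemma}
\begin{proof}
The first case is \eqref{rel1}. For $1\leq j\leq n$ we have $g(\pi^n,\pi^j)=\sum_{d\bmod\pi^j}\chi_\pi(d)^j$.
This is zero if $j<n$ and is $N(\pi)^n-N(\pi)^{n-1}$ if $j=n$. The second and third cases now follow from
\eqref{rel1} and \eqref{rel2}. In the last case $\chi_c(d)\psi(\pi^nd/c)=\chi_{c'}(d)\psi(d/c')$ for all
$d\in R$.
\end{proof}

For the rest of this section the character of $\bmu_{2m}$ varies, and we show it as a subscript.

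\begin{lemma}\label{jacobilem}
Let $\eta_1,\dots,\eta_k$ be nontrivial characters of $\bmu_{2m}$ whose product is nontrivial. There is a
continuous unitary character $\xi$ of $F^\times$ such that, for all squarefree $c\in R$,
\[
\tg_{\eta_1}(c)\cdots\tg_{\eta_k}(c)=\mu(c)^{k-1}\xi(c)\,\tg_{\eta_1\cdots\eta_k}(c).
\]
\end{lemma}
\begin{proof}
The ring $R/cR$ is a product of finite fields. All the multiplicative and additive characters involved are
nontrivial on each of them. The relation between Gauss and Jacobi sums \cite[Chap.~8]{IR} therefore gives
\[
g_{\eta_1}(c)\cdots g_{\eta_k}(c)=g_{\eta_1\cdots\eta_k}(c)\prod_{\mathfrak p\mid c}J(\mathfrak p),\qquad
J(\mathfrak p):=\sum_{\substack{x_1,\dots,x_k\in(R/\mathfrak p)^\times\\x_1+\dots+x_k=1}}\ \prod_{j=1}^k
\eta_j\Big(\Big(\frac{x_j}{\mathfrak p}\Big)\Big).
\]
By Weil's theorem \cite{Wei52}, the map $\mathfrak p\mapsto(-1)^{k-1}J(\mathfrak p)N(\mathfrak p)^{-(k-1)/2}$
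extends to a unitary Hecke character unramified outside $S$. Weil works over $\Q(\bmu_{2m})$, and by the
Hasse--Davenport relation the character for $K$ is his character composed with the norm. The value of such a
Hecke character at $cR$ is $\xi(c)$, where $\xi^{-1}$ is its component on $F^\times$.
\end{proof}

Let $\rho$ be the quadratic character of $\bmu_{2m}$, and let $n'$ be the order of $\eta\rho$. Both $\eta$ and
$\eta\rho$ square to a character of order $m$. Hence
\begin{equation}\label{orders}
n,n'\in\{m,2m\},\qquad\text{and}\qquad n=n'=2m\ \text{ if $m$ is even}.
\end{equation}
In particular, replacing $\eta$ by $\eta\rho$ does not change $m$.

\begin{lemma}\label{mobiuslem}
There is a smooth function $\Psi$ on $F^\times$ with $|\Psi|=1$, satisfying $\Psi([X]x)=X^{it_0}\Psi(x)$ for a
fixed real $t_0$, such that
\[
\mu(c)\tg_\eta(c)=\Psi(c)\,\tg_{\eta\rho}(c)\qquad\text{for all }0\neq c\in R.
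\]
\end{lemma}
\begin{proof}
By \eqref{rel3} we may take $c$ squarefree. Then $g_\rho(c)=\sum_{x\bmod c}\psi(x^2/c)$. Let $\psi_v$ be the local
components of the standard adelic character, and let $\gamma_v(c)$ be the Weil index of $x\mapsto\psi_v(x^2/c)$
on $K_v$. It has modulus $1$ and depends only on the class of $c$ modulo squares. For $v\notin S$ it is $1$ if
$v\nmid c$, and is the normalised Gauss sum of $\psi_v(x^2/c)$ over the residue field if $v\mid c$. Since
$\psi(x^2/c)=\prod_{v\mid c}\overline{\psi_v(x^2/c)}$ for $x\in R$, the product formula $\prod_v\gamma_v(c)=1$
of \cite{Wei64} gives
\[
\tg_\rho(c)=\prod_{v\notin S}\overline{\gamma_v(c)}=\prod_{v\in S}\gamma_v(c)=:\gamma_S(c).
\]
Here $\gamma_S$ is a function on $F^\times/F^{\times2}$. Apply Lemma \ref{jacobilem} to $\eta$ and $\rho$, and
take $\Psi:=\xi/\gamma_S$. The scaling property holds because $[X]$ is a square.
\end{proof}

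\section{Metaplectic Poincar\'e series}\label{metasec}

\subsection{The metaplectic group and the Kubota symbol}
Let $G:=\SL_2(F)=G_\infty\times G_f$, split according to the archimedean and finite places of $S$. For $x\in F$
and $y\in F^\times$ put
\[
u(x):=\mat1x01,\qquad t(y):=\mat{y^{-1}}00y,\qquad w_y:=\mat0{-1/y}y0,
\]
and let $U:=u(F)$ and $\Gamma_\infty:=u(R)$. The bottom row $r(z)$ of $z\in G$ identifies $U\backslash G$ with
\[
\mathcal V:=\prod_{v\in S}\big(K_v^2\setminus\{0\}\big).
\]
The group $G$ is unimodular. We normalise its Haar measure so that the quotient measure on $\mathcal V$ is the
restriction of the measure on $F^2$.

For $z=\mat abcd\in\SL_2(K_v)$, put $\ell(z):=c$ if $c\neq0$ and $\ell(z):=d$ otherwise. Kubota's cocycle
\cite{Kub67} is
\begin{equation}\label{cocycle}
\sigma(z,z'):=\prod_{v\in S}\Big(\frac{\ell(z_vz_v')}{\ell(z_v)},\frac{\ell(z_vz_v')}{\ell(z_v')}\Big)_v .
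\end{equation}
The metaplectic group $\tG$ is the set $G\times\bmu_{2m}$ with multiplication
$(z,\zeta)(z',\zeta')=(zz',\zeta\zeta'\sigma(z,z'))$. All archimedean places of $K$ are complex, so
\eqref{cocycle} shows that
\begin{equation}\label{split}
\sigma(z,z')=1\quad\text{if $z$ or $z'$ lies in }U\cup G_\infty.
\end{equation}
We identify $z\in U\cup G_\infty$ with $(z,1)$, and we apply $r$ to elements of $\tG$ through their projection
to $G$.

For $\gamma\in\SL_2(R)$ with bottom row $(c,d)$, put $\kappa(\gamma):=\big(\frac dc\big)$ if $c\neq0$ and
$\kappa(\gamma):=1$ if $c=0$. Kubota's theorem \cite{Kub69}, in the form for $S$-integers given by Brubaker and
Bump \cite{BB}, states that $\kappa(\gamma\gamma')=\sigma(\gamma,\gamma')\kappa(\gamma)\kappa(\gamma')$. In other
words,
\[
\gamma\mapsto\widetilde\gamma:=(\gamma,\kappa(\gamma))
\]
is a homomorphism $\SL_2(R)\to\tG$. We need nothing else from the theory of metaplectic forms.

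A function $f$ on $\tG$ is \emph{genuine} if $f(z,\zeta)=\eta(\zeta)f(z,1)$. If $f$ and $f'$ are genuine, then
$f\overline{f'}$ descends to $G$. For $0\neq b\in R$, let $\Gamma_0(b)$ be the group of matrices in $\SL_2(R)$
with lower left entry in $bR$. Suppose that $f$ is genuine, Borel, bounded and left $\Gamma_\infty$-invariant, and
vanishes unless $r(z)$ lies in a compact subset of $\mathcal V$. Its Poincar\'e series of level $b$ is the
locally finite sum
\[
P_f(z):=\sum_{\gamma\in\Gamma_\infty\backslash\Gamma_0(b)}f(\widetilde\gamma z).
\]
For two such functions, unfolding gives
\begin{equation}\label{unfold}
\langle P_f,P_{f'}\rangle:=\int_{\Gamma_0(b)\backslash G}P_f\overline{P_{f'}}\,dz
=\int_{\Gamma_\infty\backslash G}P_f\overline{f'}\,dz.
\end{equation}

\subsection{Kloosterman sums}
For $\nu,\nu'\in R$ and $0\neq c\in R$ put
\[
\Kl(\nu,\nu';c):=\sum_{\substack{a,d\bmod c\\ad\equiv1\bmod c}}\chi_c(d)\psi\Big(\frac{\nu a+\nu'd}{c}\Big).
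\]
Thus $\Kl(0,0;c)=g(0,c)$. Writing $\tau(c)$ for the number of ideals dividing $c$, we have
\begin{equation}\label{weil}
|\Kl(\nu,\nu';c)|\leq\tau(c)N\big(\gcd(\nu,\nu',c)\big)^{1/2}N(c)^{1/2}.
\end{equation}
To see this, reduce to $c=\pi^j$ by the Chinese remainder theorem. The character $\chi_c$ is then periodic
modulo $\pi$. The bound is trivial if $\pi^j$ divides both $\nu$ and $\nu'$. Otherwise we may remove their common
power of $\pi$ and assume that $\gcd(\nu,\nu',\pi)=1$. The case $j=1$ is Weil's bound \cite{Wei48}. If $j\geq2$,
then averaging over the substitutions $d\mapsto d(1+\pi^{\lceil j/2\rceil}y)$ leaves only the terms with
$\nu'd^2\equiv\nu\bmod\pi^{\lfloor j/2\rfloor}$. As $\pi\nmid2$, they lie in at most two classes modulo
$\pi^{\lfloor j/2\rfloor}$. Each class contributes $N(\pi)^{j/2}$ in absolute value. This is immediate for even
$j$, and for odd $j$ it follows from the size of a quadratic Gauss sum modulo $\pi$.

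\subsection{Norms of Poincar\'e series}
Let $\mathcal C\subset\mathcal V$ be compact, let $Y>0$, and let $\mathcal N\subset R$ be finite. We say that $f$
is of \emph{type $(\mathcal N,Y,\mathcal C)$} if $f=\sum_{\nu\in\mathcal N}f_\nu$, where each $f_\nu$ is a genuine
Borel function such that
\[
|f_\nu|\leq1,\qquad f_\nu(u(x)z)=\psi(\nu x)f_\nu(z),\qquad f_\nu(z)=0\ \text{ unless }\
r(z)\in[Y^{1/2}]\mathcal C.
\]

\begin{prop}\label{normprop}
For each compact $\mathcal C\subset\mathcal V$ there is a compact $\mathcal B\subset F$ with the following
property. If $f$ is of type $(\mathcal N,Y,\mathcal C)$, then its Poincar\'e series of level $b$ satisfies
\[
\|P_f\|^2\ll_{\mathcal C}Y\Big(|\mathcal N|+\sum_{\nu,\nu'\in\mathcal N}\
\sum_{0\neq c\in bR\cap[Y]\mathcal B}\frac{|\Kl(\nu,\nu';c)|}{N(c)}\Big).
\]
\end{prop}
\begin{proof}
Insert the definition of $P_f$ in the right side of \eqref{unfold}. The cosets in
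$\Gamma_\infty\backslash\Gamma_0(b)$ correspond to the coprime bottom rows $(c,d)$ with $b\mid c$.

The cosets with $c=0$ are represented by $t(e)$ with $e\in R^\times$. Only units with
$e\mathcal C\cap\mathcal C\neq\emptyset$ contribute, and there are $O(1)$ of them because $R$ is discrete. Left
translation by $t(e)$ preserves $\Gamma_\infty\backslash G$ and its measure. By the Cauchy--Schwarz inequality
and orthogonality on $F/R$, each such unit contributes at most
\[
\int_{\Gamma_\infty\backslash G}|f|^2\,dz=\sum_{\nu\in\mathcal N}\int_{\Gamma_\infty\backslash G}|f_\nu|^2\,dz
\leq|\mathcal N|\operatorname{vol}\big([Y^{1/2}]\mathcal C\big)\ll|\mathcal N|Y.
\]

Now fix $c\neq0$. If $\gamma$ has upper left entry $a$ and bottom row $(c,d)$, then \eqref{split} gives
\[
\widetilde\gamma=u(a/c)\,\big(w_c,\big(\tfrac dc\big)\big)\,u(d/c).
\]
Summing over $d$ in one class modulo $c$ unfolds the integral to $G$. After the substitution
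$z\mapsto u(-d/c)z$, the total contribution of $c$ becomes
\[
\sum_{\nu,\nu'\in\mathcal N}\Kl(\nu,\nu';c)\int_Gf_\nu\big((w_c,1)z\big)\overline{f_{\nu'}(z)}\,dz.
\]
The bottom row of $w_cz$ is $c$ times the top row of $z$. Replacing $z$ by $t([Y^{1/2}])z$, we see that the
integral is bounded by the measure of the set of $z\in G$ with bottom row in $\mathcal C$ and top row in
$c^{-1}[Y]\mathcal C$. Since $\det z=1$, this set is empty unless $|c/[Y]|_v\ll1$ for all $v\in S$, which defines
$\mathcal B$. For a fixed bottom row $r\in\mathcal C$, the possible top rows form a line $\{r_0+xr:x\in F\}$.
Those in $c^{-1}[Y]\mathcal C$ have each $x_v$ in a ball of measure $\ll|[Y]/c|_v$. The set therefore has measure
$\ll Y/N(c)$.
\end{proof}

\begin{corollary}\label{normcor}
Let $b$ be squarefree, and let $f$ be of type $(\mathcal N,Y,\mathcal C)$. If $\mathcal N=\{0\}$, then
\begin{equation}\label{eisnorm}
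\|P_f\|^2\ll_{\eps,\mathcal C}(2+Y)^\eps\,Y\Big(1+\frac{Y^{1/n}}{N(b)}\Big).
\end{equation}
If every $\nu\in\mathcal N$ is nonzero, coprime to $b$ and of norm $O(Y)$, then
\begin{equation}\label{poinorm}
\|P_f\|^2\ll_{\eps,\mathcal C}(2+Y)^\eps\,Y|\mathcal N|\Big(1+\frac{|\mathcal N|Y^{1/2}}{N(b)}\Big).
\end{equation}
\end{corollary}
\begin{proof}
If $0\neq c\in R\cap[Y]\mathcal B$, then $1\leq N(c)\ll Y$, and hence $Y^{-1}\ll|c/[Y]|_v\ll1$ for all $v\in S$.
By the $S$-unit theorem, an ideal has $O((2+Y)^\eps)$ such generators. At this cost we may replace the sum over
$c$ in Proposition \ref{normprop} by a sum over ideals $\mathfrak c\subset bR$ of norm $O(Y)$.

If $\mathcal N=\{0\}$, then by \eqref{rel3} only $\mathfrak c=\mathfrak e^n$ contributes, and $b\mid\mathfrak e$
because $b$ is squarefree. There are $O(Y^{1/n}/N(b))$ such ideals, and each term is at most $1$. This proves
\eqref{eisnorm}. The bound \eqref{poinorm} follows from \eqref{weil}, the divisor bound, and
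\[
\sum_{\substack{N(\mathfrak c)\ll Y\\b\mid\mathfrak c}}\frac{N(\gcd(\nu,\mathfrak c))^{1/2}}{N(\mathfrak c)^{1/2}}
\leq\sum_{\mathfrak d\mid\nu}N(\mathfrak d)^{1/2}
\sum_{\substack{N(\mathfrak c)\ll Y\\b\mathfrak d\mid\mathfrak c}}\frac1{N(\mathfrak c)^{1/2}}
\ll\frac{\tau(\nu)Y^{1/2}}{N(b)}.\qedhere
\]
\end{proof}

\section{The large sieves of Goldmakher--Louvel and de Faveri}\label{sievesec}
The restriction of $\eta$ to $\bmu_m$ is injective. So $\chi_b(a)^2$ is the $m$th power residue symbol
$\big(\frac ab\big)_m$, viewed in $\C$ through an embedding of $K$. The following inequalities descend from
Heath-Brown's quadratic and cubic large sieves \cite{HB95,HB00}.

\begin{theorem}[{\cite[Corollary~1.2]{GL}, \cite[Theorem~1.1]{dF}}]\label{sieve}
For complex numbers $\beta_b$, real $A,B\geq1$ and $\eps>0$ we have
\[
\sum_{\substack{a\in\mathcal R\\N(a)\leq A}}\mu^2(a)
\Big|\sum_{\substack{b\in\mathcal R\\N(b)\leq B}}\mu^2(b)\beta_b\chi_b(a)^2\Big|^2
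\ll_\eps(AB)^\eps\,\Xi_m(A,B)\sum_{\substack{b\in\mathcal R\\N(b)\leq B}}|\beta_b|^2,
\]
where $\Xi_2(A,B):=A+B$, and
\[
\Xi_m(A,B):=A+B+A^{1-1/m}B^{2/m}+A^{2/m}B^{1-1/m}\qquad(m\geq3).
\]
\end{theorem}

\begin{remark}
Both references use the Hecke characters of Fisher--Friedberg and Friedberg--Hoffstein--Lieman, which are indexed
by ideals. By their construction \cite[\S2.3]{dF}, the character attached to $aR$ is
$b\mapsto\big(\frac{e_aa}{b}\big)_m$ for some $e_a\in R^\times$. To obtain the form above, split the sum over $a$
by the class of $e_a$ in the finite group $R^\times/R^{\times m}$, and absorb $\big(\frac{e_a}{b}\big)_m$ into
$\beta_b$.
\end{remark}

\section{Preliminary reductions}\label{redsec}
Fix $W$ as in Theorem \ref{mainthm}. For a parameter $D$ put
\begin{align*}
\Sigma_1&:=\sum_{\substack{a\in\mathcal R\\N(a)\leq D}}\mu(a)\sum_{0\neq c\in aR}\tg(c)
\log\Big(\frac{N(c)}{N(a)}\Big)W\Big(\frac c{[X]}\Big),\\
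\Sigma_2&:=X^{it_0}\sum_{\substack{b\in\mathcal R\\N(b)\leq D}}\mu(b)\log N(b)\sum_{0\neq c\in bR}
\tg_{\eta\rho}(c)\,(\Psi W)\Big(\frac c{[X]}\Big),\\
\Sigma_3&:=\sum_{e\in R^\times}\ \sum_{\substack{a,b\in\mathcal R\\N(a),N(b)>D}}\mu(a)\log N(b)\,\tg(eab)\,
W\Big(\frac{eab}{[X]}\Big),
\end{align*}
where $\Psi$ and $t_0$ are as in Lemma \ref{mobiuslem}.

\begin{lemma}\label{declem}
If $X$ is large in terms of $W$ and $1\leq D\leq X^{2/5}$, then
\[
\sum_{0\neq c\in R}\tg(c)\Lambda(c)W\Big(\frac c{[X]}\Big)=\Sigma_1+\Sigma_2+\Sigma_3.
\]
\end{lemma}
\begin{proof}
We have $\Lambda(c)=\sum\mu(a)\log N(b)$, summed over $a,b\in\mathcal R$ with $abR=cR$. Since $N(c)\asymp X$, at
most one of $N(a)$ and $N(b)$ is at most $D$. The terms with $N(a)\leq D$ give $\Sigma_1$, and those with
$N(a),N(b)>D$ give $\Sigma_3$. By \eqref{rel3} only squarefree $c$ contribute, and for these
$\mu(a)=\mu(b)\mu(c)$. Lemma \ref{mobiuslem} now shows that the terms with $N(b)\leq D$ give $\Sigma_2$.
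\end{proof}

\section{Type-II estimates}\label{type2sec}

\begin{prop}\label{type2prop}
Let $X^{1/3}\leq D\leq X^{2/5}$ and $\eps>0$. Then
\[
\Sigma_3\ll_{\eps,W}\begin{cases}
X^{1+\eps}D^{-1/2}&\text{if }m=2,\\
X^{1-\frac1{2m}+\eps}D^{-\frac{m-3}{2m}}&\text{if }m\geq3.
\end{cases}
\]
\end{prop}
\begin{proof}
In a nonzero term, $a$ and $b$ are squarefree and $N(ab)\asymp X$. By \eqref{reps}, the unit $e$ then lies in a
finite set independent of $X$. We fix $e$, the classes of $a$ and $b$ in $F^\times/F^{\times2m}$, and dyadic
ranges $N(a)\sim A$ and $N(b)\sim B$ with $A,B\geq D$ and $AB\asymp X$. There are $O(\log 2X)$ choices in all.

By \eqref{rel2} and \eqref{recip} we have
\[
\tg(eab)=\zeta\,\chi_a(e)\tg(a)\cdot\chi_b(e)\tg(b)\cdot\chi_b(a)^2,
\]
where the root of unity $\zeta$ depends only on the two classes. If $(a,b)\neq1$, then both sides vanish. The
Fourier transform of $W$ on the group $F^\times$ is integrable, so Fourier inversion separates $a$ from $b$ in
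$W(eab/[X])$ at the cost of a bounded factor. We are left with a bilinear form
\[
\sum_{N(a)\sim A}\ \sum_{N(b)\sim B}\mu^2(a)\mu^2(b)\alpha_a\beta_b\chi_b(a)^2,\qquad
\alpha_a,\beta_b\ll\log2X.
\]
By \eqref{recip} we may interchange $a$ and $b$, so we assume that $B\leq A$. The Cauchy--Schwarz inequality and
Theorem \ref{sieve} bound the form by $X^{1/2+\eps}\Xi_m(A,B)^{1/2}$. We have $\Xi_2(A,B)\ll X/D$. For $m\geq3$
we have
\[
\Xi_m(A,B)\ll A+A^{1-1/m}B^{2/m}\ll XD^{-1}+X^{1-1/m}D^{-(m-3)/m},
\]
and the last term dominates because $D\geq X^{1/3}$.
\end{proof}

\section{Amplification and Type-I estimates}\label{type1sec}
For $X>0$, $\nu\in R$, $0\neq b\in R$ and a smooth compactly supported $W$ on $F^\times$, put
\[
T_\nu(b,X,W):=\frac1X\sum_{0\neq c\in bR}g(\nu,c)W\Big(\frac c{[X]}\Big).
\]
We first bound these sums on average over an arbitrary set of indices.

\begin{prop}\label{avgprop}
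Let $W$ run over a bounded family, and let $\mathcal A\subset F^\times$ be compact. Let $b$ be squarefree,
$X>0$ and $H\geq1$, and let $\mathcal N\subset R\cap[H]\mathcal A$ consist of elements coprime to $b$. Then
\[
\Big(\sum_{\nu\in\mathcal N}|T_\nu(b,X,W)|\Big)^2\ll_\eps(X+H)^\eps\,|\mathcal N|
\Big(1+\frac{|\mathcal N|H^{1/2}}{N(b)}\Big)\Big(1+\frac{(X^2/H)^{1/n}}{N(b)}\Big).
\]
\end{prop}
\begin{proof}
We begin by realising the sums $T_\nu:=T_\nu(b,X,W)$ as Fourier coefficients. Fix a smooth compactly supported
$V$ on $F$ such that $\widehat V(x'):=\int_FV(x)\overline{\psi(x'x)}\,dx$ satisfies $|\widehat V|\geq1$ on
$\mathcal A$. Any nonnegative $V$ of mass $2$ supported close enough to $0$ will do. Define a genuine left
$U$-invariant function by
\[
\Phi(z,\zeta):=\eta(\zeta)W(c)V(d/c)\qquad\text{if }r(z)=(c,d)\text{ with }c\in F^\times,
\]
and by $\Phi(z,\zeta):=0$ if $c\notin F^\times$. It vanishes unless $r(z)$ lies in a fixed compact subset of
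$\mathcal V$. Put
\[
Y:=X^2/H,\qquad y:=[Y^{1/2}],\qquad h:=[H^{1/2}],
\]
and let $E_\Phi$ be the Poincar\'e series of level $b$ attached to $z\mapsto\Phi(t(y)^{-1}z)$.

If $\gamma$ has bottom row $(c,d)$, then $t(y)^{-1}\gamma u(x)t(h)$ has bottom row
$\big(c/[X],(cx+d)h/y\big)$. By \eqref{split} it follows that
\[
E_\Phi(u(x)t(h))=\sum_{0\neq c\in bR}\ \sum_{d\in R}\chi_c(d)\,W\Big(\frac c{[X]}\Big)
V\Big([H]\Big(x+\frac dc\Big)\Big).
\]
Splitting $d$ into classes modulo $c$, we obtain
\[
\int_{F/R}E_\Phi(u(x)t(h))\overline{\psi(\nu x)}\,dx=\frac XH\,\widehat V\Big(\frac\nu{[H]}\Big)T_\nu.
\]
Choose $\lambda_\nu$ with $|\lambda_\nu|\leq1$ and $\overline{\lambda_\nu}\,\widehat V(\nu/[H])T_\nu=|T_\nu|$. Put
$\Theta(x):=\sum_{\nu\in\mathcal N}\lambda_\nu\psi(\nu x)$ and
\[
I_\Phi(k):=\int_{F/R}E_\Phi(u(x)t(h)k)\overline{\Theta(x)}\,dx\qquad(k\in\tG).
\]
Then $I_\Phi$ is genuine, and
\begin{equation}\label{I1}
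I_\Phi(1)=\frac XH\sum_{\nu\in\mathcal N}|T_\nu|.
\end{equation}

Next we replace this value by an integral over $k$. Choose a compact open subgroup $\Omega_f\subset G_f$,
depending only on $V$ and on the family of weights, that is small enough for the following two properties.
The function $W(c)V(d/c)$ is right $\Omega_f$-invariant. For $z$ in its support and $k\in\Omega_f$, the ratio
$\ell(z_vk_v)/\ell(z_v)$ is a $2m$th power at each $v\in S$. By \eqref{cocycle}, both $\Phi$ and $I_\Phi$ are then
right invariant under $(k,1)$ for all $k\in\Omega_f$.

Fix a compact neighbourhood $\Omega_\infty$ of the identity in $G_\infty$, and put
$\Omega:=\Omega_\infty\times\Omega_f$. A left invariant differential operator $\partial$ on $G_\infty$ satisfies
$\partial I_\Phi=I_{\partial\Phi}$. The Sobolev inequality on $\Omega_\infty$ therefore gives
\begin{equation}\label{sobolev}
|I_\Phi(1)|\ll\sum_\partial\int_\Omega|I_{\partial\Phi}(k)|\,dk,
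\end{equation}
where $\partial$ runs over a fixed finite set of such operators.

Fix $\partial$. Let $\phi:=I_{\partial\Phi}/|I_{\partial\Phi}|$ at the points above $\Omega$ where
$I_{\partial\Phi}\neq0$, and let $\phi:=0$ elsewhere. This is a genuine Borel function. Put
\[
f:=\sum_{\nu\in\mathcal N}f_\nu,\qquad
f_\nu(z):=\lambda_\nu\int_F\psi(\nu x)\,\phi\big(t(h)^{-1}u(-x)z\big)\,dx.
\]
Then $f_\nu(u(x)z)=\psi(\nu x)f_\nu(z)$, and $f_\nu(z)=0$ unless $r(z)\in h\,r(\Omega)$. Since
$t(h)^{-1}u(-x)=u(-[H]x)t(h)^{-1}$, the integrand is supported on a set of $x$ of measure $O(1/H)$. So a fixed
multiple of $Hf$ is of type $(\mathcal N,H,r(\Omega))$, and \eqref{poinorm} gives
\begin{equation}\label{Pfbound}
\|P_f\|^2\ll H^{-1+\eps}|\mathcal N|\Big(1+\frac{|\mathcal N|H^{1/2}}{N(b)}\Big).
\end{equation}
The function $\partial\Phi$ is uniformly bounded, and its support lies in that of $\Phi$. So a fixed multiple of
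$z\mapsto\partial\Phi(t(y)^{-1}z)$ is of type $(\{0\},Y,\mathcal C)$ for a fixed $\mathcal C$, and
\eqref{eisnorm} gives
\begin{equation}\label{Ebound}
\|E_{\partial\Phi}\|^2\ll(2+Y)^\eps\,Y\Big(1+\frac{Y^{1/n}}{N(b)}\Big).
\end{equation}

Finally we apply \eqref{unfold}. Write the integral over $F$ in the definition of $f$ as an integral over $F/R$
of a sum over $R$, and use that sum to unfold $\Gamma_\infty\backslash G$ to $G$. This gives
\begin{align*}
\langle E_{\partial\Phi},P_f\rangle
&=\int_{F/R}\overline{\Theta(x)}\int_GE_{\partial\Phi}(z)\,\overline{\phi\big(t(h)^{-1}u(-x)z\big)}\,dz\,dx\\
&=\int_GI_{\partial\Phi}(k)\overline{\phi(k)}\,dk=\int_\Omega|I_{\partial\Phi}(k)|\,dk.
\end{align*}
We bound the left side by the Cauchy--Schwarz inequality, \eqref{Pfbound} and \eqref{Ebound}. Since
$Y/H=(X/H)^2$, the proposition follows from \eqref{I1} and \eqref{sobolev}.
\end{proof}

We now take for $\mathcal N$ a set of $n$th powers of primes.

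\begin{proof}[Proof of Theorem \ref{levelthm}]
We may assume that $X$ is large, and that $N(b)\ll X$ since otherwise the sum is empty. The sum equals
$X^{1/2}T_1(b,X,W_0)$, where $W_0(x):=W(x)N(x)^{-1/2}$. Put
\[
L:=N(b)^{\frac2{n+2}},\qquad H:=L^n,\qquad\Delta:=L^{-1/2}+X^{1/n}L^{-1}N(b)^{-1/2}.
\]
Fix a small $\delta>0$. It suffices to show that $T_1(b,X,W_0)\ll_\delta X^{2\delta}\Delta$.

Suppose first that $L\leq X^\delta$. Proposition \ref{avgprop}, applied with $\mathcal N=\{1\}$ and with $1$ in
place of $H$, gives
\[
T_1(b,X,W_0)\ll X^\delta\big(1+X^{1/n}N(b)^{-1/2}\big)\leq X^\delta L\Delta\leq X^{2\delta}\Delta.
\]

From now on $L>X^\delta$, and the numbers $L$, $H$ and $\Delta$ stay fixed. Consider a triple $(b',X',W')$ in
which $b'$ is a squarefree multiple of $b$, $0<X'\leq X$, and $W'$ lies in a given bounded family. We claim that
\begin{equation}\label{step}
|T_1(b',X',W')|\leq O(X^\delta\Delta)+3\,|T_1(b'',X'',W'')|
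\end{equation}
for another such triple with
\begin{equation}\label{shrink}
\frac{X''}{N(b'')}\leq\frac2L\cdot\frac{X'}{N(b')},
\end{equation}
where $W''$ lies in a bounded family determined by the given one.

We may assume that $N(b')\ll X$, as otherwise the left side of \eqref{step} vanishes. Let $\mathcal P$ be the set
of primes $\pi\in\mathcal R$ with $L/2<N(\pi)\leq L$ and $\pi\nmid b'$. Only $O(1/\delta)$ primes of this size
divide $b'$, so $|\mathcal P|\asymp L/\log L$ by the prime ideal theorem. By \eqref{reps}, the elements
$\pi^n/[H]$ lie in a fixed compact set $\mathcal A\subset F^\times$. The functions
\[
W'_\pi(x):=W'\big(x\pi^n/[H]\big)
\]
therefore lie in a bounded family. For $\pi\in\mathcal P$, Lemma \ref{heckelem} gives the identity
\begin{align}\label{hecke}
T_{\pi^n}(b',X',W')&=T_1(b',X',W')-T_1(b'\pi,X',W')\nonumber\\
&\quad+\frac{N(\pi)^n-N(\pi)^{n-1}}{H}\,T_1\Big(b',\frac{X'}H,W'_\pi\Big)
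+\frac{N(\pi)^{n-1}}H\,T_1\Big(b'\pi,\frac{X'}H,W'_\pi\Big).
\end{align}
The first two terms on the right come from the moduli $c$ coprime to $\pi$, and the last two from $c=\pi^nc'$.
Each of the last three terms has a coefficient of modulus at most $1$ and a triple that satisfies \eqref{shrink}.

We have $|\mathcal P|H^{1/2}\ll L^{1+n/2}=N(b)\leq N(b')$. Proposition \ref{avgprop} with
$\mathcal N=\{\pi^n:\pi\in\mathcal P\}$ thus gives
\[
\frac1{|\mathcal P|}\sum_{\pi\in\mathcal P}|T_{\pi^n}(b',X',W')|
\ll X^\delta L^{-1/2}\Big(1+\frac{X^{2/n}}{LN(b)}\Big)^{1/2}\leq X^\delta\Delta.
\]
Choose $\pi$ for which $|T_{\pi^n}(b',X',W')|$ is at most this average. Then \eqref{hecke} proves \eqref{step}.

Starting from $(b,X,W_0)$, we apply \eqref{step} a total of $J:=\lceil2/\delta\rceil$ times. All the weights that
occur lie in one bounded family depending only on $W$ and $\delta$. By \eqref{shrink}, the final triple satisfies
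\[
X''/N(b'')\leq(2/L)^JX\leq2^JX^{-1}.
\]
Every nonzero $c\in b''R$ has $N(c)\geq N(b'')$, so the final sum is empty once $X$ is large. Hence
$T_1(b,X,W_0)\ll3^JX^\delta\Delta$, as required.
\end{proof}

\begin{corollary}\label{type1cor}
Let $n\geq4$ with $n\neq6$, and let $D\leq X^{2/5}$. Suppose that $D\geq X^{3/8}$ if $n=4$, and that
$D\geq X^{1/3}$ otherwise. Then
\[
\Sigma_1,\ \Sigma_2\ll_{\eps,W}X^{\frac12+\eps}D^{\frac{2m+1}{2m+2}}.
\]
\end{corollary}
\begin{proof}
In $\Sigma_1$ write $\log(N(c)/N(a))=\log(X/N(a))+\log N(c/[X])$, and apply Theorem \ref{levelthm} with the
weights $W$ and $W\log N$. In $\Sigma_2$ apply it with the character $\eta\rho$ and the weight $\Psi W$. Summing
over the level gives the bound
\[
X^\eps\Big(X^{\frac12}D^{\frac{j+1}{j+2}}+X^{\frac12+\frac1j}D^{\frac12-\frac2{j+2}}\Big),
\]
with $j=n$ for $\Sigma_1$ and $j=n'$ for $\Sigma_2$. The first term dominates when
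$D\geq X^{2(j+2)/(j(j+4))}$. If $n=4$, then $j=4$ by \eqref{orders}, and this exponent is $3/8$. Otherwise
$m\geq4$, so $j\geq5$ by \eqref{orders}, and the exponent is at most $14/45<1/3$. The result follows because
$j\leq2m$.
\end{proof}

\section{Proof of Theorem \ref{mainthm}}

\begin{proof}[Proof of Theorem \ref{mainthm}]
We may assume that $X$ is large. We combine Lemma \ref{declem}, Proposition \ref{type2prop} and Corollary
\ref{type1cor}.

If $n=4$, take $D=X^{3/8}$. Then
\[
\Sigma_1,\Sigma_2\ll X^{1/2+\eps}D^{5/6}=X^{13/16+\eps},\qquad\Sigma_3\ll X^{1+\eps}D^{-1/2}=X^{13/16+\eps}.
\]
In the remaining cases $m\geq4$. Take $D=X^\alpha$ with
\[
\alpha:=\frac{m^2-1}{3m^2-m-3}\in\Big(\frac13,\frac25\Big).
\]
The Type-I and Type-II exponents then agree:
\[
\frac12+\frac{2m+1}{2m+2}\,\alpha=1-\frac1{2m}-\frac{m-3}{2m}\,\alpha=\frac56-\frac{m-3}{6(3m^2-m-3)}=\theta_n.
\qedhere
\]
\end{proof}

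\begin{proof}[Proof of Corollary \ref{momentcor}]
The character $\eta^k$ has order $n/\gcd(n,k)$, which does not divide $6$. By \eqref{rel3} only prime $c$
contribute, and for these Lemma \ref{jacobilem} gives $\tg(c)^k=(-1)^{k-1}\xi(c)\tg_{\eta^k}(c)$. Now apply
Theorem \ref{mainthm} in order $n/\gcd(n,k)$, with the same set $S$ and the weight $\xi W$.
\end{proof}

\begin{thebibliography}{DDHL23}

\bibitem[BB06]{BB}
B.~Brubaker and D.~Bump, \emph{On Kubota's Dirichlet series}, J. Reine Angew. Math. \textbf{598} (2006),
159--184.

\bibitem[BGL14]{BGL}
V.~Blomer, L.~Goldmakher, and B.~Louvel, \emph{$L$-functions with $n$-th-order twists}, Int. Math. Res. Not.
IMRN (2014), no.~7, 1925--1955.

\bibitem[DDHL23]{DDHL}
C.~David, A.~Dunn, A.~Hamieh, and H.~Lin, \emph{Quartic Gauss sums over primes and metaplectic theta functions},
arXiv:2306.11875.

\bibitem[dF26]{dF}
A.~de~Faveri, \emph{Optimal large sieve for fixed order characters}, arXiv:2610.04045.

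\bibitem[DR24]{DR}
A.~Dunn and M.~Radziwi{\l\l}, \emph{Bias in cubic Gauss sums: Patterson's conjecture}, Ann. of Math. (2)
\textbf{200} (2024), no.~3, 967--1057.

\bibitem[GL13]{GL}
L.~Goldmakher and B.~Louvel, \emph{A quadratic large sieve inequality over number fields}, Math. Proc. Cambridge
Philos. Soc. \textbf{154} (2013), no.~2, 193--212.

\bibitem[HB95]{HB95}
D.~R. Heath-Brown, \emph{A mean value estimate for real character sums}, Acta Arith. \textbf{72} (1995), no.~3,
235--275.

\bibitem[HB00]{HB00}
D.~R. Heath-Brown, \emph{Kummer's conjecture for cubic Gauss sums}, Israel J. Math. \textbf{120} (2000), 97--124.

\bibitem[HBP79]{HBP}
D.~R. Heath-Brown and S.~J. Patterson, \emph{The distribution of Kummer sums at prime arguments}, J. Reine Angew.
Math. \textbf{310} (1979), 111--130.

\bibitem[IR90]{IR}
K.~Ireland and M.~Rosen, \emph{A classical introduction to modern number theory}, second ed., Graduate Texts in
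Mathematics, vol.~84, Springer-Verlag, New York, 1990.

\bibitem[IS95]{IS}
H.~Iwaniec and P.~Sarnak, \emph{$L^\infty$ norms of eigenfunctions of arithmetic surfaces}, Ann. of Math. (2)
\textbf{141} (1995), no.~2, 301--320.

\bibitem[Ji26]{Ji}
X.~Ji, \emph{Proof of the quasi Riemann hypothesis using $\Q[i]$}, arXiv:2611.16665.

\bibitem[Kub67]{Kub67}
T.~Kubota, \emph{Topological covering of $\SL(2)$ over a local field}, J. Math. Soc. Japan \textbf{19} (1967),
114--121.

\bibitem[Kub69]{Kub69}
T.~Kubota, \emph{On automorphic functions and the reciprocity law in a number field}, Lectures in Mathematics,
Kyoto University, No.~2, Kinokuniya, Tokyo, 1969.

\bibitem[Ma26]{Ma}
Z.~Y. Ma, \emph{Optimal homological vanishing: cancellation of character sums and Patterson's conjecture over
$\mathbb{F}_q[t]$}, arXiv:2606.26440.

\bibitem[OAI26a]{OAIa}
OpenAI, \emph{An unconditional first moment for cubic Gauss sums}, preprint, September 2026,
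\url{github.com/openai/math}.

\bibitem[OAI26b]{OAIb}
OpenAI, \emph{The quasi-Riemann hypothesis: a zero-free half-plane $\Re s>7/8$}, preprint, September 2026,
and its companion preprint for $\Re s>11/12$, \url{github.com/openai/math}.

\bibitem[Pat78]{Pat78}
S.~J. Patterson, \emph{On the distribution of Kummer sums}, J. Reine Angew. Math. \textbf{303/304} (1978),
126--143.

\bibitem[Pat87]{Pat87}
S.~J. Patterson, \emph{The distribution of general Gauss sums and similar arithmetic functions at prime
arguments}, Proc. London Math. Soc. (3) \textbf{54} (1987), no.~2, 193--215.

\bibitem[Wei48]{Wei48}
A.~Weil, \emph{On some exponential sums}, Proc. Nat. Acad. Sci. U.S.A. \textbf{34} (1948), 204--207.

\bibitem[Wei52]{Wei52}
A.~Weil, \emph{Jacobi sums as ``Gr\"ossencharaktere''}, Trans. Amer. Math. Soc. \textbf{73} (1952), 487--495.

\bibitem[Wei64]{Wei64}
A.~Weil, \emph{Sur certains groupes d'op\'erateurs unitaires}, Acta Math. \textbf{111} (1964), 143--211.

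\end{thebibliography}
\end{document}
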